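\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\mem}{mem}
\DeclareMathOperator{\av}{av}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\bb}{\mathfrak b}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Por}{\mathbb P}
\newcommand{\Qor}{\mathbb Q}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\theoremstyle{definition}
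\newtheorem{definition}[theorem]{Definition}
\newtheorem{context}[theorem]{Context}
\newtheorem{question}[theorem]{Question}

\title{Cicho\'n's diagram when $\non(\M)<\cov(\M)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming GCH, we determine exactly which values, regular or singular, a ccc poset can give to the cardinals of Cicho\'n's diagram subject to $\non(\M)<\cov(\M)$. In particular, all four orderings of Cicho\'n's maximum with $\non(\M)<\cov(\M)$ are consistent, and so is $\cf(\cov(\M))<\add(\M)$.
\end{abstract}
\maketitle

\section{Introduction}

In which orders can the cardinal characteristics of measure and category appear? Which of them can be singular, and with which cofinalities? Let $\N$ and $\M$ be the ideals of null and of meager sets. The inequalities that ZFC proves between their characteristics, $\bb$, $\dd$ and $\cc=2^{\aleph_0}$ form Cicho\'n's diagram (see \cite{BJ}):
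\[
\begin{array}{ccccccccccc}
&&\cov(\N)&\to&\non(\M)&\to&\cof(\M)&\to&\cof(\N)&\to&\cc\\
&&&&\uparrow&&\uparrow\\
&&\uparrow&&\bb&\to&\dd&&\uparrow\\
&&&&\uparrow&&\uparrow\\
\aleph_1&\to&\add(\N)&\to&\add(\M)&\to&\cov(\M)&\to&\non(\N)
\end{array}
\]
We consider the case $\non(\M)\le\cov(\M)$, in which $\add(\M)=\bb$ and $\cof(\M)=\dd$.

Goldstern, Mej\'ia and Shelah \cite{GMS} separated the left side of the diagram, with regular values, $\cov(\N)<\bb$ and $\cov(\M)=\cc$. Starting from their iteration, Goldstern, Kellner and Shelah \cite{GKS} obtained ten different values, a situation called \emph{Cicho\'n's maximum}. In their model $\cov(\N)<\bb$ and $\dd<\non(\N)$. Kellner, Shelah and T\u anasie \cite{KST} reversed both of these inequalities. Both constructions use large cardinals, which were eliminated in \cite{GKMS}. As for singular values, Shelah \cite{Sh} proved that $\cov(\N)$ may have countable cofinality, and Cardona, Mej\'ia and Uribe-Zapata \cite{CMU} separated the left side with $\cov(\N)$ singular. They also report a model, due to Goldstern, Kellner, Mej\'ia and Shelah and using large cardinals, of Cicho\'n's maximum with singular values on the right side.

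We give a complete description. An \emph{assignment} is a tuple of uncountable cardinals with
\[
\theta_1\le\theta_i\le\theta_4\le\lambda_4\le\lambda_i\le\lambda_1\le\lambda\qquad(i=2,3).
\]
No relation is assumed between $\theta_2$ and $\theta_3$, or between $\lambda_2$ and $\lambda_3$. A poset \emph{realizes} the assignment if it forces $\cc=\lambda$ and
\begin{align*}
\add(\N)&=\theta_1,&\cov(\N)&=\theta_2,&\bb&=\theta_3,&\non(\M)&=\theta_4,\\
\cof(\N)&=\lambda_1,&\non(\N)&=\lambda_2,&\dd&=\lambda_3,&\cov(\M)&=\lambda_4.
\end{align*}

\begin{theorem}\label{class}
Assume GCH. An assignment in which $\theta_4<\lambda_4$, or in which $\theta_4$ is regular, is realized by a ccc poset if and only if the following hold.
\begin{enumerate}
\item[(a)] $\theta_1$ and $\theta_3$ are regular, and $\cf(\lambda)>\omega$.
\item[(b)] $\cf(\lambda_1),\cf(\lambda_2),\cf(\lambda_4)\ge\theta_1$ and $\cf(\lambda_3),\cf(\theta_4)\ge\theta_3$.
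\item[(c)] If $\theta_2\le\theta_3$, then $\cf(\theta_2)>\omega$.
\item[(d)] If $\lambda_4=\lambda_3$, then $\cf(\lambda_4)\ge\theta_4$. If $\lambda_2=\lambda$, then $\cf(\lambda_2)\ge\theta_2$.
\end{enumerate}
\end{theorem}

Conditions (a)--(d) reflect known theorems of ZFC; what is new is that there are no further restrictions. Here are some special cases.
\begin{enumerate}
\item Cicho\'n's maximum is consistent with $\cov(\N)<\bb$ and $\non(\N)<\dd$, and also with $\bb<\cov(\N)$ and $\dd<\non(\N)$. These are the two remaining orderings with $\non(\M)<\cov(\M)$, listed as open in \cite[Section 6]{CM}.
\item In each of the four orderings, all entries other than $\aleph_1$, $\add(\N)$ and $\add(\M)=\bb$ can be singular at once, without large cardinals. This answers \cite[Questions 12.2 and 12.3]{CMU}.
\item It is consistent that $\add(\M)=\aleph_2$ and $\cov(\M)=\aleph_{\omega_1}$. Take $\theta_1=\theta_2=\aleph_1$, $\theta_3=\theta_4=\aleph_2$, $\lambda_4=\aleph_{\omega_1}$, and all other values $\lambda_4^+$. This answers negatively the question of Bartoszy\'nski and Judah \cite{BJ2} whether $\cf(\cov(\M))\ge\add(\M)$.
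\end{enumerate}
We do not treat $\cov(\M)<\non(\M)$, nor the case in which these two cardinals are equal and singular.

\section{Informal overview}

\subsection{Partial generics}
As in \cite{JS,Br,GMS}, we iterate with finite support subposets of the usual localization, random, Hechler and eventually different forcings. Each coordinate has a \emph{memory}, a set of earlier coordinates, and uses the conditions that are Borel functions of the generic reals in its memory. Suitable memories easily make the left side at least as large, and the right side at most as large, as we want. For the opposite inequalities we must show that certain Cohen reals remain unbounded.

\subsection{Copying a condition}
Memories will not be transitive. To control the iteration, we enlarge its index set to a countably saturated structure. Whether a condition forces a Borel statement then depends only on the isomorphism type of a countable configuration. So a single condition forcing that $\dot y$ bounds a Cohen real has many copies, each making a different demand on the same name $\dot y$. We get a contradiction by putting enough copies into one generic filter. The final model is generated by the original coordinates alone, so the size of the enlargement does not matter. The combination of non-transitive memory with a highly symmetric iteration goes back to \cite{Sh}.

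\subsection{Making the copies compatible}
For $\bb$ and $\non(\M)$ we need infinitely many copies, and we take limits of conditions. This idea comes from Miller \cite{Mi} and \cite{GMS} for ultrafilters, and from \cite{Sh,KST,CMU} for finitely additive measures. In those iterations the memories are closed under the limits in advance. Ours are not. Instead, we move the configuration to another saturated structure, in which the limits do lie in the right memories.

For $\cov(\N)$ we use finitely many copies. If they could not be combined, we would obtain protocols with a bounded number of rounds by which two distrustful players select a random string. Sanghvi and Vadhan \cite{SV} proved that there are no such protocols.

\section{Background on relations, posets and limits}

Let $\mu$ be the Lebesgue measure on $2^\omega$, and let $\langle C^n_v:v<\omega\rangle$ list the clopen sets of measure at most $2^{-n}$. Put $\mathcal Y_1=\prod_n[\omega]^{\le n}$, $\mathcal Y_2=2^\omega$ and $\mathcal Y_0=\mathcal Y_3=\mathcal Y_4=\omega^\omega$. For $v,n<\omega$ and $y\in\mathcal Y_j$, let $v\sqsubset^n_jy$ mean
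\[
v\in y(n)\ \ (j=1),\qquad y\notin C^n_v\ \ (j=2),\qquad v\le y(n)\ \ (j=3),\qquad v\ne y(n)\ \ (j=4).
\]
For $f\in\omega^\omega$, write $f\sqsubset_jy$, and say that $y$ \emph{bounds} $f$, if $f(n)\sqsubset_j^ny$ for almost all $n$. Let $\bb_j$ be the least size of a subset of $\omega^\omega$ with no common bound. Let $\dd_j$ be the least size of a subset of $\mathcal Y_j$ containing a bound for every $f$. By the standard characterizations \cite[Sections 2.3 and 2.4]{BJ}, the pairs $(\bb_j,\dd_j)$ for $j=1,2,3,4$ are
\[
(\add(\N),\cof(\N)),\quad(\cov(\N),\non(\N)),\quad(\bb,\dd),\quad(\non(\M),\cov(\M)).
\]

\begin{definition}
A condition $a\in\Qor_j$ has a \emph{stem} $s$, which is a finite initial segment of a member of $\mathcal Y_j$. It determines a nonempty closed set $[a]\subseteq[s]=\{y\in\mathcal Y_j:s\subseteq y\}$. We put $a\le b$ iff $[a]\subseteq[b]$.
\begin{itemize}
\item[$\Qor_0$:] $a=s$.
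\item[$\Qor_1$:] $a=(s,w,\varphi)$, where $w\le|s|$ and $\varphi:\omega\to[\omega]^{\le w}$. The set $[a]$ consists of the $y\in[s]$ with $\varphi(n)\subseteq y(n)$ for all $n\ge|s|$.
\item[$\Qor_2$:] $a=(s,K)$, where $[a]=K\subseteq[s]$ is closed and of positive measure. The \emph{loss} of $a$ is $1-\mu(K)/\mu([s])$.
\item[$\Qor_3$:] $a=(s,f)$, where $f\in\omega^\omega$. The set $[a]$ consists of the $y\in[s]$ with $f(n)\le y(n)$ for all $n\ge|s|$.
\item[$\Qor_4$:] $a=(s,w,\varphi)$, where $w<\omega$, $\varphi(n)\subseteq\omega$ and $|\varphi(n)|\le w^{n+1}$ for all $n$. The set $[a]$ consists of the $y\in[s]$ with $y(n)\notin\varphi(n)$ for all $n\ge|s|$.
\end{itemize}
We call $w$ the \emph{width}. For $j\ne2$, the loss of a condition is $0$.
\end{definition}

With the usual coding these posets are Borel. For $j=0,3,4$, finitely many conditions with the same stem have a common extension.

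A \emph{generalized limit} is a linear functional $L$ on $\ell^\infty$ with $\liminf\le L\le\limsup$. We write $L_kz(k)$ for $L(z)$, and $\av_\sigma$ for the average over a nonempty finite set. For $a,r\in\Qor_2$ put $P(a|r)=\mu([a]\cap[r])/\mu([r])$. For $a,r\in\Qor_4$ put $P(a|r)=1$ if the stem of $r$ extends that of $a$ and is an initial segment of a member of $[a]$, and $P(a|r)=0$ otherwise.

\begin{lemma}\label{limit}
Let $j\in\{2,4\}$ and $0<\eps<1$, let $L$ be a generalized limit, and let $\Sigma_k$ $(k<\omega)$ be nonempty finite sets. Suppose that the conditions $a_{k,\sigma}\in\Qor_j$ $(\sigma\in\Sigma_k)$ have the same stem $s$, have loss at most $\eps$, and have the same width $w$ if $j=4$. Then there is $b\in\Qor_j$ such that
\[
L_k\av_{\sigma\in\Sigma_k}P(a_{k,\sigma}|r)\ge1-\eps\qquad\text{for all }r\le b.
\]
The same $b$ works in any forcing extension, for any generalized limit extending $L$.
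\end{lemma}

\begin{proof}
Let $j=2$. The set function $B\mapsto L_k\av_\sigma\mu(B\cap[a_{k,\sigma}])$ is additive and bounded by $\mu$, so it is a measure with a Borel density $f$. The mean of $f$ on $[s]$ is at least $1-\eps$. Hence there is a closed $K\subseteq[s]$ of positive measure on which $f\ge1-\eps$. Put $b=(s,K)$. In an extension, the corresponding measure has the same values on clopen sets, and therefore the same density.

Let $j=4$ and $a_{k,\sigma}=(s,w,\varphi_{k,\sigma})$. Let $h(n,v)$ be the $L$-limit of the proportion of $\sigma\in\Sigma_k$ with $v\in\varphi_{k,\sigma}(n)$. Then $\sum_vh(n,v)\le w^{n+1}$. So $\psi(n)=\{v:h(n,v)>\eps2^{-n-1}\}$ has size at most $(2w/\eps)^{n+1}$. Put $b=(s,\lceil2w/\eps\rceil,\psi)$. If $r\le b$ has stem $t$, then $t\supseteq s$, and the displayed limit is at least $1-\sum_{|s|\le n<|t|}h(n,t(n))\ge1-\eps$. This computation is unchanged in an extension.
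\end{proof}

\begin{lemma}\label{HB}
Let $L\in V$ be a generalized limit. In a forcing extension, let $z_i\in\ell^\infty$ and $\delta_i\in\mathbb R$, for $i$ in some index set. Suppose that $L(g)\ge\sum\rho_i\delta_i$ whenever the $\rho_i$ are finitely many nonnegative rationals, $g\in\ell^\infty\cap V$ and $g\ge\sum\rho_iz_i$. Then $L$ extends to a generalized limit $L'$ with $L'(z_i)\ge\delta_i$ for all $i$. In particular, $L$ always has an extension.
\end{lemma}

\begin{proof}
The functional $L^*(z)=\inf\{L(g):g\in\ell^\infty\cap V,\ g\ge z\}$ is sublinear and at most $\limsup$. The linear functionals below $L^*$ form a weak$^*$ compact convex set $E$ of generalized limits extending $L$. By the Hahn--Banach theorem, $L^*(z)=\max_{L'\in E}L'(z)$. If no member of $E$ meets all requirements, then by compactness none meets some finite set of them. Separation in finite dimension gives rationals $\rho_i\ge0$ with $L^*(\sum\rho_iz_i)<\sum\rho_i\delta_i$, contrary to the hypothesis.
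\end{proof}

In a \emph{selection protocol} for $2^l$, two players send public messages in a prescribed order. An honest player draws each message from a prescribed distribution depending on the earlier messages. A dishonest player may use any strategy. The output is a string in $2^l$ determined by the messages. We only need finite sets of messages and dyadic probabilities.

\begin{theorem}[Sanghvi and Vadhan \cite{SV}]\label{SV}
Let $m<\omega$ and $\delta<1$. For all sufficiently large $l$, no selection protocol for $2^l$ with at most $m$ rounds guarantees that, whenever one of the players is honest, the output has statistical distance at most $\delta$ from the uniform distribution.
\end{theorem}

Here the statistical distance is $\max_{T\subseteq2^l}(\Pr[\text{output}\in T]-|T|2^{-l})$. Their lower bound on the number of rounds is $\log^*l-\log^*\log^*l-O(1)$.

\section{Frames and their iterations}

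Put $1^*=1$, $2^*=0$ and $3^*=4^*=3$.

\begin{definition}
A \emph{frame} of height $\delta$ is a set $I$ of \emph{coordinates}, each with a \emph{level} $\lev(\alpha)<\delta$ and a \emph{kind} in $\{0,\dots,4\}$, together with relations $\prec_1,\dots,\prec_4$. We let $\prec_0$ be empty and write $\preceq_j$ for ``$\prec_j$ or equal''. For $j=1,\dots,4$ we require:
\begin{enumerate}
\item[(F1)] $\alpha\prec_j\beta$ implies $\lev(\alpha)<\lev(\beta)$;
\item[(F2)] ${\prec_1}\subseteq{\prec_j}\subseteq{\prec_4}$;
\item[(F3)] $\alpha\preceq_1\alpha'\prec_j\beta'\preceq_{j^*}\beta$ implies $\alpha\prec_j\beta$.
\end{enumerate}
The \emph{memory} of a coordinate $\beta$ of kind $j$ is $\mem(\beta)=\{\alpha:\alpha\prec_j\beta\}$. For $W\subseteq I$ put
\[
W_j=\{\alpha\in I:\alpha\preceq_j\beta\text{ for some }\beta\in W\}.
\]
An \emph{embedding} is an injection preserving levels, kinds, the relations and their negations. The frame $I$ is \emph{saturated} if, for all countable frames $U\subseteq U'$ of height $\delta$, every embedding of $U$ into $I$ extends to $U'$.
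\end{definition}

If $I$ is saturated, then so is its part $I_{<\nu}$ below level $\nu$, as a frame of height $\nu$. If $U$ is a frame, pulling back its structure along a surjection $U'\to U$ makes $U'$ a frame, and every section of the surjection is an embedding.

\begin{lemma}\label{sat}
Every frame $I$ is a subframe of a saturated frame $\bar I$ of the same height with the following property. For each $\beta\in\bar I\setminus I$ there is a countable $W\subseteq I$ such that, for $\alpha\in I$, $\alpha\prec_2\beta$ implies $\alpha\in W_1$, and $\alpha\prec_3\beta$ implies $\alpha\in W_3$.
\end{lemma}

\begin{proof}
We first amalgamate frames $J$ and $U'$ over a common subframe $U=J\cap U'$. A \emph{$j$-path} consists of some $\prec_1$-edges, then one $\prec_j$-edge, then some $\prec_{j^*}$-edges, each edge lying in $J$ or in $U'$. On $J\cup U'$, put $\alpha\prec_j\beta$ if there is a $j$-path from $\alpha$ to $\beta$. Then (F1)--(F3) hold.

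Two consecutive edges on the same side can be merged, leaving a $j$-path. An edge with both ends in $U$ lies on both sides. So a shortest $j$-path either is a single edge, or has two edges and joins $J\setminus U$ and $U'\setminus U$ through a point of $U$. Thus $J$ and $U'$ are subframes of the amalgam. Moreover, for $\alpha\in J$ and $\beta\in U'\setminus U$, $\alpha\prec_2\beta$ implies $\alpha\in U_1$, and $\alpha\prec_3\beta$ implies $\alpha\in U_3$.

Starting from $I$, iterate such amalgamations with $U'$ countable, taking unions at limits. Do this in $\omega_1$ rounds, each of which solves all extension problems over the frame from the previous rounds. The result is saturated. For a new point $\beta$ added over $U$, let $W$ be the union of $U\cap I$ and the sets already attached to the points of $U\setminus I$.
\end{proof}

\begin{definition}
A \emph{term} for a coordinate $\alpha$ of kind $j$ is a Borel function from $\prod_{\beta\in u}\mathcal Y_{\mathrm{kind}(\beta)}$ to $\Qor_j$, where $u\subseteq\mem(\alpha)$ is countable. We call $u$ its \emph{support}.

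We define the poset $\Por(I)$ and the generic reals $x=\langle x_\alpha:\alpha\in I\rangle$ by recursion on levels. Terms are evaluated at $x$. The values of the ground model terms for $\alpha$ form a subposet $Q_\alpha$ of $\Qor_j$. A condition $p$ is a finite partial function on $I$ such that each $p(\alpha)$ is a term for $\alpha$. We put $q\le p$ if $\dom p\subseteq\dom q$ and, for all $\alpha\in\dom p$,
\[
q\rest I_{<\lev(\alpha)}\Vdash q(\alpha)\le p(\alpha).
\]
The real $x_\alpha$ is the unique point lying in $[a]$ for all $a$ in the generic filter on $Q_\alpha$. The countable set $\supp p$ is the union of $\dom p$ and the supports of the terms of $p$.
\end{definition}

Thus $\Por(I)$ is a finite support iteration whose step $\nu$ is the finite support product of the $Q_\alpha$ of level $\nu$. It is also an iteration of the individual $Q_\alpha$ along any well-order of $I$ in which levels do not decrease.

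The poset $Q_\alpha$ is closed under finitary Borel operations coded in the ground model. In particular, for $a,b\in Q_\alpha$ there is $b'\le b$ in $Q_\alpha$ with $b'\le a$ or $[b']\cap[a]=\emptyset$. Indeed, if $b\not\le a$, restrict $b$ to a suitable basic open set or, in kind $2$, intersect it with $a$ if this leaves positive measure. Hence
\begin{equation}\label{read}
p\in G\iff x_\alpha\in[p(\alpha)]\text{ for all }\alpha\in\dom p.
\end{equation}
The usual density arguments also take place inside $Q_\alpha$. So if $\alpha$ has kind $j\ge1$, $u\subseteq\mem(\alpha)$ is countable and $F$ is a Borel function into $\omega^\omega$, with $u,F\in V$, then
\begin{equation}\label{dominate}
\Vdash F(x\rest u)\sqsubset_jx_\alpha.
\end{equation}

The \emph{loss} of a term is the supremum of the losses of its values. A term is \emph{uniform} if all its values have the same stem $s$ and (in kinds $1,4$) the same width $w$, its loss is less than $1/2$, and $2w\le|s|$ in kind $1$. Two uniform terms for $\alpha$ with the same stem have a common extension, computed pointwise. A condition is \emph{uniform} if its terms are uniform and their losses add up to less than $1/2$.

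\begin{lemma}\label{ccc}
Every condition $p$ has a uniform extension whose new coordinates lie below the top level of $\dom p$. The poset $\Por(I)$ is ccc. Every name for a real is forced to equal $F(x\rest W)$ for some countable $W\subseteq I$ and Borel $F$ in $V$.
\end{lemma}

\begin{proof}
We obtain total loss less than any given $\eps\in(0,1/2]$, by induction on the top level $\nu$. Strengthen the terms at level $\nu$ pointwise so that $2w\le|s|$ in kind $1$ and, by the Lebesgue density theorem, their total loss is less than $\eps/2$. Extend $p\rest I_{<\nu}$ to decide their stems and widths. Wherever a term takes a value of another form, replace that value by a fixed condition of the decided form and loss $0$. Now apply the induction hypothesis to the lower part, with $\eps/2$.

Uniform conditions with the same stems at their common coordinates are compatible. So the $\Delta$-system lemma gives the ccc. The last assertion follows from the ccc and \eqref{read}.
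\end{proof}

Embeddings act on terms and conditions by renaming coordinates.

\begin{lemma}[Transfer]\label{transfer}
Let $I,J$ be saturated frames of the same height, $W\subseteq I$ countable, and $e:W\to J$ an embedding. For conditions $p,q$ with support in $W$ and Borel sets $B$:
\begin{enumerate}
\item[(a)] $q\le p$ iff $e(q)\le e(p)$;
\item[(b)] $p\Vdash_{\Por(I)}x\rest W\in B$ iff $e(p)\Vdash_{\Por(J)}x\circ e\in B$.
\end{enumerate}
If $I$ is a subframe of $J$, then $\Por(I)$ is a complete subposet of $\Por(J)$.
\end{lemma}

\begin{proof}
Use induction on the height. Part (a) follows from (b) for the frames $I_{<\lev(\alpha)}$ and $J_{<\lev(\alpha)}$, where $\alpha\in\dom p$.

By saturation, $e$ can be extended so that its domain, or its range, contains the support of any given condition. Together with (a), this shows that $e$ preserves compatibility in both directions. It also preserves, in both directions, predensity of a countable set below a condition.

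We prove (b) by induction on the construction of $B$, for all $W,e,p$ at once; dummy coordinates do not affect this induction. The statement $s\subseteq x_\alpha$ has the form $r\in G$, and $p$ forces it iff $\{r\}$ is predense below $p$. Countable intersections are immediate. Finally, $p$ forces the complement of $B$ iff no $q\le p$ forces $B$. This is preserved, by (a), the induction hypothesis and extension of $e$.

The last assertion follows because maximal antichains are countable.
\end{proof}

\section{A method to construct limits}

\begin{definition}
A \emph{column} $C$ in a frame consists of an \emph{error} $\eps_C\in(0,1)$, nonempty finite sets $\Sigma_k$ $(k<\omega)$, and pairs $(\alpha_{k,\sigma},a_{k,\sigma})$ for $\sigma\in\Sigma_k$. The coordinates $\alpha_{k,\sigma}$ all have the same level and kind, and $a_{k,\sigma}$ is a uniform term for $\alpha_{k,\sigma}$ of loss at most $\eps_C$. In the extension, let $d_C(k)$ be the proportion of $\sigma\in\Sigma_k$ with $x_{\alpha_{k,\sigma}}\notin[a_{k,\sigma}]$.

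A \emph{system} is a countable set of columns, on finitely many levels, together with a finite set $\Delta$ of coordinates, the \emph{root}, such that:
\begin{enumerate}
\item[(S1)] Each $\alpha\in\Delta$ occurs in exactly one column and is the only coordinate of that column. If $\alpha$ has kind $0$, $1$ or $3$, all terms of that column are equal.
\item[(S2)] Each coordinate outside $\Delta$ occurs with at most one value of $k$ in the whole system.
\item[(S3)] All terms occurring at the same coordinate have the same stem and width. If the coordinate has kind $1$, they are equal.
\end{enumerate}
\end{definition}

\begin{mainlemma}\label{main}
For every system in a saturated frame $I$, some condition in $\Por(I)$ forces that
\begin{equation}\label{star}
\liminf_k\sum_C\rho_Cd_C(k)\le\sum_C\rho_C\eps_C
\end{equation}
for all finite sets of columns and all nonnegative rational weights $\rho_C$.
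\end{mainlemma}

\begin{proof}
Let $W$ be the countable set of all coordinates in the system and in the supports of its terms. The assertion to be forced is Borel in $x\rest W$. By Lemma~\ref{transfer}, it is enough to force it, by some condition, for one copy of $W$ in some saturated frame of the same height. We handle many copies at once and select among them by a free set argument in the style of Kuratowski \cite{Ku}.

\smallskip\noindent\emph{The copies.}
List the members of $\Delta$ of kinds $2$ and $4$ as $\alpha_0,\dots,\alpha_{m-1}$, with nondecreasing levels. For $\beta\in W$ let $A(\beta)=\{i<m:\beta\notin\mem(\alpha_i)\}$. By (F3), $\gamma\prec_1\beta$ implies $A(\gamma)\subseteq A(\beta)$. Put
\[
T=\prod_{i<m}\omega_{m-i},\qquad e_t(\beta)=(\beta,t\rest A(\beta))\quad(t\in T),\qquad W^*=\bigcup_{t\in T}e_t[W].
\]
Put $(\gamma,s)\prec_1(\beta,s')$ iff $\gamma\prec_1\beta$ and $s\subseteq s'$. Pull back the levels, kinds and other relations from $W$. Then $W^*$ is a frame, and each $e_t$ is an embedding. The point $e_t(\beta)$ determines $e_t(\gamma)$ for all $\gamma\prec_1\beta$. Hence, by (S3), at a copy of a coordinate of kind $1$ all the copied systems use one and the same term. Write $d_{C,t}$ for $d_{e_t(C)}$.

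We go through the finitely many levels of the system in increasing order. When treating the level of $\alpha_i$ we choose an ordinal $\tau_i<\omega_{m-i}$. Call $t\in T$ \emph{active} if $t(i)=\tau_i$ for all $\tau_i$ chosen so far. On reaching level $\nu$ we shall have:
\begin{enumerate}
\item[(i)] a saturated frame $J$ containing the set $W^*$, such that $e_t:W\to J$ is an embedding for each active $t$, and each point of $J$ has only countably many $\preceq_1$-predecessors in $W^*$;
\item[(ii)] a $\Por(J_{<\nu})$-name $\dot L$ for a generalized limit and, for each active $t$, a condition $q_t\in\Por(J_{<\nu})$ forcing $\dot L(d_{C,t})\le\eps_C$ for all columns $C$ below level $\nu$.
\end{enumerate}
To start, apply Lemma~\ref{sat} to $W^*$, take any $\dot L$, and let each $q_t$ be empty.

\smallskip\noindent\emph{Putting the limits into the memories.}
Let $\alpha_i$ have level $\nu$ and column $C$. For active $t$, apply Lemma~\ref{limit} in the $\Por(J_{<\nu})$-extension to $\dot L$, $\eps_C$ and the terms of $e_t(C)$. By Lemma~\ref{ccc}, the resulting condition is a Borel function $b_{C,t}$ of $x\rest u_{i,t}$, for a countable $u_{i,t}\subseteq J_{<\nu}$. The restriction of $e_t$ to $W\cap\mem(\alpha_i)$ does not depend on $t(i)$. So we can choose $b_{C,t}$ and $u_{i,t}$ independently of $t(i)$.

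Choose the ordinals $\tau_i$ of this level in increasing order of $i$. Once $\tau_{i'}$ is fixed for all $i'<i$, there are at most $\aleph_{m-i-1}$ sets $u_{i,t}$ with $t$ active. By (i), we can choose $\tau_i<\omega_{m-i}$ so that all these sets are contained in
\[
O_i=\{\gamma\in J_{<\nu}:\text{there is no }(\beta,s)\in W^*\text{ with }(\beta,s)\preceq_1\gamma,\ i\in\dom s,\ s(i)=\tau_i\}.
\]
Let $j\in\{2,4\}$ be the kind of $\alpha_i$. For each $\gamma\in O_i$ and each copy $\alpha'\in W^*$ of $\alpha_i$, add to $J$ the relation $\gamma\prec_j\alpha'$, and the relations $\gamma\prec_4\beta$ for all $\beta\succeq_3\alpha'$. Since $O_i$ is closed downwards under $\prec_1$, the result is a frame. We have not changed $\prec_1$, $\prec_3$ or $J_{<\nu}$.

If $t$ is still active, $e_t$ is still an embedding. Indeed, $e_t(\gamma)\in O_i$ implies $i\notin A(\gamma)$, that is, $\gamma\prec_j\alpha_i$. So by (F2) and (F3), each added relation between points of $e_t[W]$ was already there. Moreover, $b_{C,t}$ is now a term for $e_t(\alpha_i)$.

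After doing this for all $\alpha_i$ of level $\nu$, extend the frame to a saturated $J'$ by Lemma~\ref{sat}. Then (i) holds for $J'$. By Lemma~\ref{transfer}, $\Por(J_{<\nu})$ is a complete subposet of $\Por(J'_{<\nu})$. Extend $\dot L$ to a $\Por(J'_{<\nu})$-name for a generalized limit. The conditions $b_{C,t}$ keep the property in Lemma~\ref{limit}. If $C$ is the column of a root coordinate of level $\nu$ and kind $0$, $1$ or $3$, let $b_{C,t}$ be the unique term of $e_t(C)$.

\smallskip\noindent\emph{Extending the generalized limit.}
Work in the $\Por(J'_{<\nu})$-extension, and let $R$ be the product of the iterands at level $\nu$. View each $b_{C,t}$ as a condition in $R$ with one coordinate. For columns of level $\nu$ outside the root, let $b_{C,t}$ be the empty condition. We claim that $R$ forces that $L$ has an extension $L'$ such that $L'(1-d_{C,t})\ge1-\eps_C$ whenever $C$ has level $\nu$, $t$ is active and $b_{C,t}$ is in the generic filter.

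We check the hypothesis of Lemma~\ref{HB}. Fix finitely many pairs $(C,t)$ with weights $\rho_{C,t}$, a sequence $g\in\ell^\infty$, and a condition $r\in R$ below the corresponding $b_{C,t}$ which forces
\[
g\ge\sum\rho_{C,t}(1-d_{C,t}).
\]
By (S2), for all large $k$ the non-root coordinates occurring with index $k$ in these columns $e_t(C)$ lie outside $\dom r$. For such $k$, choose $r_k\le r$ at random, as follows. At each coordinate, consider the finitely many conditions that occur there with index $k$ in these columns.
\begin{itemize}
\item At a non-root coordinate of kind other than $2$, take a common extension of all of them.
\item At a non-root coordinate of kind $2$, with stem $s$, choose a random point of $[s]$. Intersect $[s]$ with those conditions that contain the point. Almost surely this has positive measure.
\item At a root coordinate $\gamma$ of kind $2$, do the same with $[r(\gamma)]$ in place of $[s]$.
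\item At a root coordinate $\gamma$ of kind $4$, take a common extension of $r(\gamma)$ and of those conditions $a$ with $P(a|r(\gamma))=1$.
\item At the other root coordinates, $r$ already extends all the conditions.
\end{itemize}
Let $h_{C,t}(k)$ be the expected proportion of the conditions of $e_t(C)$ with index $k$ that $r_k$ extends. Since $r_k\le r$, we have $g(k)\ge\sum\rho_{C,t}h_{C,t}(k)$ for all large $k$. Also $L(h_{C,t})\ge1-\eps_C$. For root columns of kinds $2$ and $4$ this is Lemma~\ref{limit}. For all other columns $h_{C,t}(k)\ge1-\eps_C$ for every large $k$. Hence $L(g)\ge\sum\rho_{C,t}(1-\eps_C)$, which proves the claim.

Add to each $q_t$ the finitely many terms $b_{C,t}$ for the root columns of level $\nu$. Extend $L'$ arbitrarily up to the next level of the system. Now (i) and (ii) hold at that level. After the last level, fix any active $t$. Then $q_t$ forces that a single generalized limit gives each $d_{C,t}$ a value at most $\eps_C$. This implies \eqref{star} for the copy $e_t$.
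\end{proof}

\section{Preservation of unbounded reals}

In this section $I$ is a saturated frame and we force with $\Por(I)$.

\begin{context}\label{array}
Let $\dot y=F(x\rest W)$ name a member of $\mathcal Y_j$, with $W$ countable, and let $c$ have kind $0$. Any condition forcing $x_c\sqsubset_j\dot y$ has a uniform extension $p$ such that
\[
p\Vdash\forall n'\ge n\ \ x_c(n')\sqsubset_j^{n'}\dot y,
\]
where $n$ is the length of the stem of $p(c)$. Fix numbers $\eps_\alpha$ $(\alpha\in\dom p)$, each greater than the loss of $p(\alpha)$, with $\sum\eps_\alpha<1/2$.

Put $U=W\cup\supp p$. Suppose that $W\subseteq X\subseteq Y\subseteq U$, that $c\notin Y$, and that $Y$ is closed downwards under $\prec_1$ in $U$. Pull back the structure of $U$ to
\[
U^*=X\cup\big((Y\setminus X)\times\omega\big)\cup\big((U\setminus Y)\times\omega\times\omega\big).
\]
By saturation we may regard $U^*$ as a subframe of $I$, with $X$ fixed. For $k,\sigma<\omega$, let $\pi_{k,\sigma}:U\to U^*$ send $\alpha$ to $\alpha$, $(\alpha,k)$ or $(\alpha,k,\sigma)$, respectively. Let $p_{k,\sigma}$ be $\pi_{k,\sigma}(p)$ with the value $\sigma$ appended to the stem at $(c,k,\sigma)$. Since $\pi_{k,\sigma}$ fixes $W$, Lemma~\ref{transfer} gives
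\begin{equation}\label{demand}
p_{k,\sigma}\Vdash\sigma\sqsubset^n_j\dot y.
\end{equation}
All terms of these conditions at a given coordinate have the same stem, width and loss. If the support of $p(\alpha)$ lies in $Y$, then $\pi_{k,\sigma}(p(\alpha))$ does not depend on $\sigma$. If it lies in $X$, that term does not depend on $k$ either. In particular, only one term occurs at a coordinate of kind $1$ outside $X$.

Suppose now that $X=U\cap W_3$. Given nonempty finite sets $\Sigma_k\subseteq\omega$, each $\alpha\in\dom p$ yields a column with error $\eps_\alpha$. It consists of the coordinates $\pi_{k,\sigma}(\alpha)$ and the terms of $p_{k,\sigma}$ at them. These columns form a system with root $X\cap\dom p$, because the terms of $p$ at members of $X$ of kinds $0,1,3$ have support in $X$.
\end{context}

\begin{theorem}\label{unb}
Let $1\le j\le4$, and let $\dot y=F(x\rest W)$ name a member of $\mathcal Y_j$, with $W$ countable. If $c\notin W_j$ has kind $0$, then $\Vdash x_c\not\sqsubset_j\dot y$.
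\end{theorem}

\begin{proof}
Suppose not. Use Context~\ref{array} with $X=U\cap W_{j^*}$ and $Y=U\cap W_j$.

\smallskip\noindent\emph{Case $j=1$.}
This is an intersection number argument, as in \cite{Ka}. Put $K=2n+2$ and consider the conditions $p_{k,k}$ for $k<K$. We build a condition by going through their coordinates in order of level. At a coordinate $\alpha\in X$ of kind $2$, averaging shows that at least $(1-\eps_\alpha)K$ of the $K$ sets have an intersection of positive measure. Extend the condition below $\lev(\alpha)$ to decide such a set of indices, and put a term for the intersection at $\alpha$. At all other coordinates of kinds $1,2$ only one term occurs. In kinds $0,3,4$ we take a common extension.

The final condition extends $p_{k,k}$ for more than $K/2$ values of $k$. By \eqref{demand} it forces $|\dot y(n)|>n$, a contradiction.

\smallskip\noindent\emph{Case $j=2$.}
Here $X=W$. Let $l\ge n$. Let $\Sigma\subseteq\omega$ contain, for each $T\subseteq2^l$ with $|T|\le2^{l-n}$, one $\sigma$ such that $C^n_\sigma=\{y:y\rest l\in T\}$. Consider the finitely many conditions $p_{k,\sigma}$ with $k<2$ and $\sigma\in\Sigma$.

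We define a selection protocol for players $0$ and $1$. Along each play we build a condition, going through the coordinates of the $p_{k,\sigma}$ in a fixed order with nondecreasing levels. All choices other than the messages are fixed in advance as functions of the earlier messages.

A coordinate $(\alpha,k)$, where $\alpha\in Y\setminus X$ has kind $2$, is a move of player $k$. Let $a_\sigma$ $(\sigma\in\Sigma)$ be the terms there, with stem $s$. It is forced that there is a dyadic probability distribution on the sets $D\subseteq\Sigma$ such that:
\begin{itemize}
\item $[s]\cap\bigcap_{\sigma\in D}[a_\sigma]$ has positive measure whenever $D$ has positive probability;
\item each $\sigma$ belongs to $D$ with probability at least $1-\eps_\alpha$.
\end{itemize}
To see this, approximate the distribution of $\{\sigma:z\in[a_\sigma]\}$ for a random $z\in[s]$. Extend the condition below $\lev(\alpha)$ to decide such a distribution. Player $k$ announces a set $D$ in its support, drawing $D$ from the distribution if honest. (An illegal message is read as a fixed legal one.) We put a term for the corresponding intersection at $(\alpha,k)$.

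At every other coordinate we put a common extension of all terms that occur. This is possible in kinds $0,3,4$. At $\alpha\in X$ of kind $1$ or $2$, the support of $p(\alpha)$ lies in $Y$. So there are at most two terms, and they are uniform with the same stem. At the remaining coordinates only one term occurs. Finally, extend the condition to decide $\dot y\rest l$, and let this string be the output.

Suppose that player $k$ is honest, and fix $\sigma\in\Sigma$. With probability greater than $1/2$, $\sigma$ lies in all sets announced by $k$. In that event the final condition extends $p_{k,\sigma}$, so it forces $\dot y\notin C^n_\sigma$. Thus every subset of $2^l$ of density at most $2^{-n}$ contains the output with probability less than $1/2$. The statistical distance from the uniform distribution is therefore at most $\max\{1/2,1-2^{-n}\}$. The protocol has at most $2|\dom p|$ moves. Neither bound depends on $l$, which contradicts Theorem~\ref{SV}.

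\smallskip\noindent\emph{Case $j=3$.}
Apply Main Lemma~\ref{main} to the system given by $\Sigma_k=\{k\}$, with all weights $1$. Since $\sum\eps_\alpha<1$, some condition forces $p_{k,k}\in G$ for infinitely many $k$. By \eqref{demand}, it forces $k\le\dot y(n)$ for infinitely many $k$, which is absurd.

\smallskip\noindent\emph{Case $j=4$.}
For each $\sigma<\omega$ take the system given by $\Sigma_k=\{\sigma\}$. By (F2) and (F3), the support of $p(\alpha)$ lies in $Y$ for every $\alpha\in X\cap\dom p$. So the root columns do not depend on $\sigma$. After identifying them, the union of these systems is again a system. By Main Lemma~\ref{main}, some condition forces that for every $\sigma$ there is $k$ with $p_{k,\sigma}\in G$. By \eqref{demand}, it forces $\dot y(n)\ne\sigma$ for every $\sigma$, which is absurd.
\end{proof}

The next lemma is needed only when $\cov(\N)$ is to have countable cofinality. The analysis of the first stage at which a real appears, and the counting at the end, adapt ideas from \cite[Lemmas 2.7 and 3.3]{Sh}.

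\begin{lemma}\label{one}
Let $\dot y$ name a member of $2^\omega$. For densely many conditions $r$ there are a countable $W\subseteq I$ and a coordinate $\beta$ such that $r\Vdash x_c\not\sqsubset_2\dot y$ whenever $c$ has kind $0$, $c\notin W_3$ and $c\not\prec_2\beta$.
\end{lemma}

\begin{proof}
Well-order $I$ with nondecreasing levels. Let $\Por_\eta$ be the iteration on the first $\eta$ coordinates, with generic filter $G_\eta$. Below any condition, take $r$ which decides the least $\eta$ with $\dot y\in V[G_\eta]$ and forces $\dot y$ to equal a particular $\Por_\eta$-name. Passing to this name and to the restriction of $r$, we may assume that $\dot y$ is a $\Por_\eta$-name and $r\in\Por_\eta$. Write $\dot y=F(x\rest W)$, with $W$ among the first $\eta$ coordinates. If $c$ is not among these coordinates, then $x_c$ is Cohen over $V[G_\eta]$, and so $x_c\not\sqsubset_2\dot y$. We may thus assume $\eta>0$ and consider only $c$ among the first $\eta$ coordinates.

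If $\eta=\zeta+1$, let $\beta$ be the last of these coordinates, and add it to $W$.

If $\eta$ is a limit, let $\beta$ be arbitrary. By the ccc, $\eta$ has a cofinal sequence $\langle\eta_l:l<\omega\rangle$, and we may assume $r\in\Por_{\eta_0}$. In $V[G_{\eta_l}]$ let $T_l$ be the tree of those $s$ such that some condition in $\Por_\eta/G_{\eta_l}$ forces $s\subseteq\dot y$. Below $r$ this tree has infinitely many branches, since $\dot y\notin V[G_{\eta_l}]$. Choose $\Por_{\eta_l}$-names $\dot y_{l,i}$ $(i<\omega)$ for distinct branches. Enlarge $W$ so that all of them are Borel functions of $x\rest W$.

Suppose that the conclusion fails for $c$. Take $p\le r$ in $\Por_\eta$ as in Context~\ref{array}, with $\beta\in\dom p$ in the successor case. Put
\[
X=U\cap W_3,\qquad Y=X\cup\{\alpha\in U:\alpha\prec_2\beta\}.
\]
Fix $M<\omega$ with $(1-2^{-n})^{M/2}<1/2$. Let $\Sigma_k$ contain, for each $T\subseteq2^{n+k}$ of size $2^k$, one $\sigma$ with $C^n_\sigma=\{y:y\rest(n+k)\in T\}$. We shall find a generic extension, and reals $y_i$ $(i<M)$ in it, such that the following holds for infinitely many $k$.
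\begin{itemize}
\item[$(*)_k$] There is $H\subseteq M$ with $|H|>M/2$ such that the $y_i$ $(i\in H)$ are distinct and, for more than half of the $\sigma\in\Sigma_k$, all of them lie outside $C^n_\sigma$.
\end{itemize}
This is a contradiction. Indeed, for large $k$, distinct $y_i$ have distinct restrictions to $n+k$. The proportion of such $\sigma$ is then at most $(1-2^{-n})^{|H|}<1/2$.

\smallskip\noindent\emph{Limit case.}
Take $l$ with $p\in\Por_{\eta_l}$, and put $y_i=\dot y_{l,i}$. The set $C^n_{x_c(n)}$ is clopen and known in $V[G_{\eta_l}]$. So $p$ forces that all branches of $T_l$ avoid it. By Lemma~\ref{transfer}, $p_{k,\sigma}$ forces that the $y_i$ are distinct and lie outside $C^n_\sigma$. Apply Main Lemma~\ref{main} with all weights $1$. It gives an extension in which, for infinitely many $k$, more than half of the $p_{k,\sigma}$ $(\sigma\in\Sigma_k)$ are in $G$. So $(*)_k$ holds with $H=M$.

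\smallskip\noindent\emph{Successor case.}
By saturation, choose distinct new coordinates $\beta_i$ $(i<M)$ with the same level, kind and relations to $U^*\setminus\{\beta\}$ as $\beta$. Define $\pi^i_{k,\sigma}$, $p^i_{k,\sigma}$ and $y_i$ from $\pi_{k,\sigma}$, $p_{k,\sigma}$ and $\dot y$ by replacing $\beta$ with $\beta_i$. No term of $p$ has $\beta$ in its support, so this moves just one coordinate of each condition. By Lemma~\ref{transfer}, $p^i_{k,\sigma}\Vdash y_i\notin C^n_\sigma$.

We claim that $y_i\ne y_{i'}$ if $i\ne i'$ and $p^i_{k,\sigma}\in G$. Let $\nu=\lev(\beta)$ and $Z=I_{<\nu}\cup(W\setminus\{\beta\})$. The reals $x_{\beta_i}$ and $x_{\beta_{i'}}$ are mutually generic over $V[x\rest Z]$. So $y_i=y_{i'}$ would imply $y_i\in V[x\rest Z]$. Then some $q\le\pi^i_{k,\sigma}(p)$ forces $y_i=F'(x\rest u)$, for a countable $u\subseteq Z$ and a Borel $F'$. Extend the inverse of $\pi^i_{k,\sigma}$ to an embedding $e$ that is also defined on $u\cup\supp q$. Then $e[u]\subseteq Z$, so $e(q)\le p$ forces $\dot y\in V[G_\zeta]$. This contradicts the choice of $r$ and proves the claim.

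In the system of Context~\ref{array}, replace the column of $\beta$ by the $M$ corresponding root columns at the $\beta_i$. If $\beta$ has kind $2$, give each of them error $\eps_\beta$ and weight $1/M$. Otherwise give each of them error $\eps_\beta/M$ and weight $1$. All other columns get weight $1$. By Main Lemma~\ref{main}, in some extension $\sum_C\rho_Cd_C(k)<1/2$ for infinitely many $k$. Fix such a $k$.

If $\beta$ does not have kind $2$, put $H=M$. If it has kind $2$, then the support of $p(\beta)$ lies in $Y$. So $d_C(k)\in\{0,1\}$ for the column $C$ of each $\beta_i$. Let $H$ be the set of $i$ for which this value is $0$; then $|H|>M/2$. In both cases, for more than half of the $\sigma\in\Sigma_k$ we have $p^i_{k,\sigma}\in G$ for all $i\in H$. This gives $(*)_k$.
\end{proof}

\section{Proof of the main result}

The construction does not need GCH, only the following cardinal arithmetic.

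\begin{maintheorem}\label{mainthm}
An assignment is realized by a ccc poset if it satisfies:
\begin{enumerate}
\item[(H1)] $\theta_1$ and $\theta_3$ are regular, and there is a regular $\kappa$ with $\theta_4\le\kappa\le\lambda_4$;
\item[(H2)] $\cf(\theta_4)\ge\theta_3$, and either $\cf(\theta_2)>\omega$ or $\theta_3<\theta_2$;
\item[(H3)] $\lambda_j^{<\theta_1}=\lambda_j$ for $j=1,2,4$, $\lambda_3^{<\theta_3}=\lambda_3$, and $\lambda^{\aleph_0}=\lambda$;
\item[(H4)] $\lambda_4^{<\theta_4}\le\lambda_3$ and $\lambda_2^{<\theta_2}\le\lambda$.
\end{enumerate}
\end{maintheorem}

The main theorem of \cite{GMS} is contained in the case where the $\theta_j$ are regular, $\theta_2\le\theta_3$, and all $\lambda_j$ equal $\lambda$.

\begin{proof}
A \emph{label} is a tuple $(A_1,\dots,A_4)$ with $A_i\in[\lambda_i]^{<\theta_i}$ and $A_1\cap\lambda_i\subseteq A_i$ for all $i$. There are at most $\lambda$ labels. Let $I$ have $\lambda$ coordinates for each level below $\kappa$, each kind and each label. Write $A_i^\alpha$ for the components of the label of $\alpha$. Put $\alpha\prec_j\beta$ iff $\lev(\alpha)<\lev(\beta)$ and
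\[
\begin{array}{lll}
j=1:&A_i^\alpha\subseteq A_i^\beta&\text{for }i=1,3,4;\\[2pt]
j=3:&A_i^\alpha\subseteq A_i^\beta&\text{for }i=3,4;\\[2pt]
j=2,4:&A_1^\alpha\cap\lambda_i\subseteq A_i^\beta&\text{for }i\in\{j,4\}.
\end{array}
\]
This is a frame of size $\lambda$. Take $\bar I\supseteq I$ as in Lemma~\ref{sat}. Let $\mathbb B$ be the complete subalgebra of the completion of $\Por(\bar I)$ generated by the reals $x_\alpha$, $\alpha\in I$. We show that $\mathbb B$, which is ccc, realizes the assignment.

The truth values of Borel statements about $x\rest W$, for countable $W\subseteq I$, form a $\sigma$-subalgebra. By the ccc it is all of $\mathbb B$. Thus every real of $V^{\mathbb B}$ has the form $F(x\rest W)$ with $W\subseteq I$ countable and $F,W\in V$. It follows that $\cc\le\lambda^{\aleph_0}=\lambda$. The Cohen coordinates give $\cc=\lambda$.

\smallskip\noindent\emph{$\bb_j\ge\theta_j$ and $\dd_j\le\lambda_j$.}
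Every $S\in[I]^{<\theta_j}$ is contained in the memory of a coordinate of kind $j$. Indeed, the levels of $S$ are bounded in $\kappa$, and we can use the following label, in which unspecified components are empty:
\[
\begin{array}{ll}
j=1:&A_i=\bigcup_{\alpha\in S}A_i^\alpha\text{ for }i=1,3,4,\text{ and }A_2=A_1\cap\lambda_2;\\[2pt]
j=3:&A_i=\bigcup_{\alpha\in S}A_i^\alpha\text{ for }i=3,4;\\[2pt]
j=2,4:&A_i=\lambda_i\cap\bigcup_{\alpha\in S}A_1^\alpha\text{ for }i\in\{j,4\}.
\end{array}
\]
These sets are small enough because $\theta_1,\theta_3$ are regular and $\cf(\theta_4)\ge\theta_3$. Apply this to the union of the supports of fewer than $\theta_j$ names for reals. By \eqref{dominate} we get $\bb_j\ge\theta_j$.

As $S$ ranges over the countable sets, at most $\lambda_j$ labels arise, by (H3) and (H4). Choose one coordinate of kind $j$ for each of these labels and each level. By \eqref{dominate}, their generic reals witness $\dd_j\le\lambda_j$.

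\smallskip\noindent\emph{$\bb_j\le\theta_j$ and $\dd_j\ge\lambda_j$.}
For $\xi<\lambda_1$, let $c_\xi$ be a coordinate of kind $0$ with label $A_i=\{\xi\}\cap\lambda_i$. If $\xi<\lambda_j$ and $c_\xi\preceq_j\beta\in I$, then $\xi\in A_j^\beta$. So for every $y=F(x\rest W)\in\mathcal Y_j$ in $V^{\mathbb B}$, Theorem~\ref{unb} gives
\begin{equation}\label{few}
\{\xi<\lambda_j:x_{c_\xi}\sqsubset_jy\}\subseteq\bigcup_{\beta\in W}A_j^\beta.
\end{equation}
The right side has size at most $\theta_j$, and less than $\theta_j$ if $\cf(\theta_j)>\omega$. Either $\theta_j<\lambda_j$, or $\theta_j=\lambda_j=\kappa$ is regular. In both cases fewer than $\lambda_j$ such sets cannot cover $\lambda_j$. Hence $\dd_j\ge\lambda_j$. If $\cf(\theta_j)>\omega$, then \eqref{few} also shows that $\{x_{c_\xi}:\xi<\theta_j\}$ has no bound, so $\bb_j\le\theta_j$.

It remains to consider $j=2$ with $\cf(\theta_2)=\omega$. Then $\theta_3<\theta_2$. Let $y\in2^\omega$. By Lemmas~\ref{one} and~\ref{sat}, there are a countable $W\subseteq I$ and $\beta\in I$ such that $x_{c_\xi}\sqsubset_2y$ implies $c_\xi\in W_3$ or $c_\xi\prec_2\beta$. Here Lemma~\ref{sat} replaces each coordinate outside $I$ by countably many coordinates of $I$, which we put into $W$. Since $\theta_2\le\lambda_2,\lambda_3$,
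\[
\{\xi<\theta_2:x_{c_\xi}\sqsubset_2y\}\subseteq A_2^\beta\cup\bigcup_{\gamma\in W}A_3^\gamma.
\]
This set has size less than $\theta_2$. So $\bb_2\le\theta_2$ in this case too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
Assume (a)--(d). Then (H1) holds with $\kappa=\theta_4$ or $\kappa=\theta_4^+$, and (H2) follows from (b) and (c). Under GCH, for infinite cardinals $\theta\le\chi$ we have $\chi^{<\theta}\le\chi^+$, and $\chi^{<\theta}=\chi$ if $\cf(\chi)\ge\theta$. This gives (H3) from (a) and (b), and (H4) from (d). So Main Theorem~\ref{mainthm} applies.

Conversely, ccc forcing preserves cofinalities. So it is enough to check (a)--(d) for the actual characteristics in a model of $\non(\M)\le\cov(\M)$. There $\add(\M)=\bb$ and $\cof(\M)=\dd$. Part (a) is standard. For $\mathcal J\in\{\M,\N\}$, both $\non(\mathcal J)$ and $\cof(\mathcal J)$ have cofinality at least $\add(\mathcal J)$; see \cite{BJ}. Bartoszy\'nski and Judah \cite{BJ1} proved $\cf(\cov(\M))\ge\add(\N)$. This gives (b). Part (c) is Bartoszy\'nski's theorem that $\cov(\N)\le\bb$ implies $\cf(\cov(\N))>\omega$ \cite{Ba}; see also \cite[Section 5.1]{BJ}.

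For (d), suppose first that $\cov(\M)=\cof(\M)=\chi$. Split a basis of $\M$ into $\cf(\chi)$ families of size less than $\chi$. Pick a point outside the union of each family. These points form a non-meager set, so $\non(\M)\le\cf(\chi)$. Finally, if $\non(\N)=\cc$, then $2^\omega$ is a union of $\cf(\cc)$ sets of size less than $\cc$, each of which is null.
\end{proof}

\section{Questions}

The levels of a frame are well-ordered, and Cohen reals appear cofinally in them. Our models therefore always have a regular cardinal in the interval $[\non(\M),\cov(\M)]$. Theorem~\ref{class} covers all assignments with this property, and leaves the following cases open.

\begin{question}
Which assignments with $\theta_4=\lambda_4$ singular can be realized?
\end{question}

\begin{question}[see \cite{CM}]
Is Cicho\'n's maximum consistent with $\cov(\M)<\non(\M)$?
\end{question}

\begin{thebibliography}{GKMS22}

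\bibitem[Bar88]{Ba}
T.~Bartoszy\'nski. On covering of real line by null sets. \emph{Pacific J. Math.}, 131(1):1--12, 1988.

\bibitem[BJ89]{BJ1}
T.~Bartoszy\'nski and H.~Judah. On the cofinality of the smallest covering of the real line by meager sets. \emph{J. Symbolic Logic}, 54(3):828--832, 1989.

\bibitem[BJ95a]{BJ2}
T.~Bartoszy\'nski and H.~Judah. On the cofinality of the smallest covering of the real line by meager sets II. \emph{Proc. Amer. Math. Soc.}, 123(6):1879--1885, 1995.

\bibitem[BJ95b]{BJ}
T.~Bartoszy\'nski and H.~Judah. \emph{Set Theory: On the Structure of the Real Line}. A K Peters, 1995.

\bibitem[Bre91]{Br}
J.~Brendle. Larger cardinals in Cicho\'n's diagram. \emph{J. Symbolic Logic}, 56(3):795--810, 1991.

\bibitem[CM22]{CM}
M.~A. Cardona and D.~A. Mej\'ia. Forcing constellations of Cicho\'n's diagram by using the Tukey order. arXiv:2203.00615, 2022.

\bibitem[CMU24]{CMU}
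M.~A. Cardona, D.~A. Mej\'ia, and A.~F. Uribe-Zapata. A general theory of iterated forcing using finitely additive measures. arXiv:2406.09978, 2024.

\bibitem[GKMS22]{GKMS}
M.~Goldstern, J.~Kellner, D.~A. Mej\'ia, and S.~Shelah. Cicho\'n's maximum without large cardinals. \emph{J. Eur. Math. Soc.}, 24(11):3951--3967, 2022.

\bibitem[GKS19]{GKS}
M.~Goldstern, J.~Kellner, and S.~Shelah. Cicho\'n's maximum. \emph{Ann. of Math.}, 190(1):113--143, 2019.

\bibitem[GMS16]{GMS}
M.~Goldstern, D.~A. Mej\'ia, and S.~Shelah. The left side of Cicho\'n's diagram. \emph{Proc. Amer. Math. Soc.}, 144(9):4025--4042, 2016.

\bibitem[JS90]{JS}
H.~Judah and S.~Shelah. The Kunen--Miller chart (Lebesgue measure, the Baire property, Laver reals and preservation theorems for forcing). \emph{J. Symbolic Logic}, 55(3):909--927, 1990.

\bibitem[Kam89]{Ka}
A.~Kamburelis. Iterations of Boolean algebras with measure. \emph{Arch. Math. Logic}, 29(1):21--28, 1989.

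\bibitem[KST19]{KST}
J.~Kellner, S.~Shelah, and A.~R. T\u anasie. Another ordering of the ten cardinal characteristics in Cicho\'n's diagram. \emph{Comment. Math. Univ. Carolin.}, 60(1):61--95, 2019.

\bibitem[Kur51]{Ku}
C.~Kuratowski. Sur une caract\'erisation des alephs. \emph{Fund. Math.}, 38:14--17, 1951.

\bibitem[Mil81]{Mi}
A.~W. Miller. Some properties of measure and category. \emph{Trans. Amer. Math. Soc.}, 266(1):93--114, 1981.

\bibitem[SV08]{SV}
S.~Sanghvi and S.~Vadhan. The round complexity of two-party random selection. \emph{SIAM J. Comput.}, 38(2):523--550, 2008.

\bibitem[She00]{Sh}
S.~Shelah. Covering of the null ideal may have countable cofinality. \emph{Fund. Math.}, 166(1--2):109--136, 2000.

\end{thebibliography}

\end{document}
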